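\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand\eps{\varepsilon}
\newcommand\Z{\mathbb{Z}}
\newcommand\E{\mathbb{E}}
\newcommand\F{\mathbb{F}}
\newcommand\cL{\mathcal{L}}
\newcommand\cA{\mathcal{A}}
\newcommand\bP{\mathbf{P}}
\newcommand\bQ{\mathbf{Q}}
\newcommand\bR{\mathbf{R}}
\newcommand\bS{\mathbf{S}}
\newcommand\KL{\mathrm{KL}}
\newcommand\dd{\mathrm{d}}

\begin{document}
\title{Higher additive energies and doubling: the sharp exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $m\geq2$. We study the least exponent $b_m$ such that every finite subset $A$ of an abelian group with $E_m(A)\geq |A|^{2m-1}/K$ has polynomially large overlap with a set of comparable size and doubling at most $K^{b_m+o(1)}$. We prove that
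$$
 b_m=\frac{\log 2}{\log C_m},\qquad C_m=\frac{(2m-1)^{m-1/2}}{(2m)^{m-1}}.
$$
Thus the optimal exponent in this form of the Balog--Szemer\'edi--Gowers theorem is $b_2=\log4/\log(27/16)=2.649\ldots$. We also prove a converse, from doubling to energy, with the reciprocal exponent. As an application, we find the sharp constant in the weak polynomial Freiman--Ruzsa theorem for energies. This contains the asymptotic upper bound of Shao and Sun for discrete cubes.
\end{abstract}
\maketitle

\section{Introduction}

Let $A$ be a nonempty finite subset of an abelian group $G$. For $m\geq2$, write $E_m(A)$ for the number of solutions of
$$
 a_1+\cdots+a_m=a_{m+1}+\cdots+a_{2m},\qquad a_i\in A.
$$
If $A+A$ is small, then $E_m(A)$ is close to its largest possible value $|A|^{2m-1}$. The Balog--Szemer\'edi--Gowers theorem \cite{BS,gowers} is a partial converse. The known bounds in the two directions do not match, and our aim is to find the exact relation between energy and doubling.

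Let $b_m$ be the infimum of those $b$ for which there is a constant $C$ with the following property. Whenever $K\geq2$ and $E_m(A)\geq|A|^{2m-1}/K$, there is a finite set $B\subset G$ such that
$$
 |A\cap B|\geq K^{-C}\max(|A|,|B|),\qquad |B+B|\leq CK^b|B|.
$$
Gowers's argument shows that $b_m$ is finite. For $m=2$, Schoen \cite{schoen} found a polynomially large set $B\subset A$ with $|B-B|\ll K^4|B|$, and Reiher and Schoen \cite{RS} obtained the same bound with $|B|\gg K^{-1/2}|A|$. They ask whether the exponent $4$ can be lowered. They also point out that lattice points in Euclidean balls rule out every exponent below $\log4/\log(27/16)$; see \cite{shao14,long} for the energy of balls. We show that, in the formulation above, no set in any abelian group is worse than a ball.

\begin{corollary}\label{cor:bsg}
For every integer $m\geq2$,
$$
 b_m=\log2\Big/\log\frac{(2m-1)^{m-1/2}}{(2m)^{m-1}}.
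$$
In particular, $b_2=\log4/\log(27/16)=2.649\ldots$.
\end{corollary}

Put
$$
 C_m=\frac{(2m-1)^{m-1/2}}{(2m)^{m-1}},\qquad \beta_m=\frac{\log2}{\log C_m}.
$$
The number $C_m^{-1/(2m)}$ is the norm of the Fourier transform from $L^{2m/(2m-1)}(\mathbb R)$ to $L^{2m}(\mathbb R)$, found by Babenko \cite{babenko} and Beckner \cite{beckner}. We write $hB$ for the $h$-fold sumset of $B$.

\begin{theorem}\label{thm:main}
Let $m,L\geq2$ be integers and let $\eps>0$. There is an integer $C=C(m,L,\eps)$ such that \textup{(i)} and \textup{(ii)} hold for every nonempty finite subset $A$ of an abelian group and every $K\geq2$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $E_m(A)\geq|A|^{2m-1}/K$, then there are a set $B=-B\subset C(A-A)$ and an element $x$ such that
$$
 |A\cap(x+B)|\geq K^{-C}\max(|A|,|B|),\qquad |B\pm B|\leq K^{\beta_m+\eps}|B|.
$$
Moreover, $|hB|\leq h^{(1+\eps)\log K/\log C_m}|B|$ for $1\leq h\leq L$.
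\item If $|A+A|\leq K|A|$ or $|A-A|\leq K|A|$, then there is a set $B\subset C(A-A)$ such that
$$
 |B|\geq K^{-C}|A|,\qquad E_m(B)\geq C^{-1}K^{-1/\beta_m-\eps}|B|^{2m-1}.
$$
\item We have $b_m\geq\beta_m$, and \textup{(ii)} fails for every $C$ if $1/\beta_m+\eps$ is replaced by a number smaller than $1/\beta_m$.
\end{enumerate}
\end{theorem}

Corollary \ref{cor:bsg} is the combination of (i) and (iii). The exponents in (i) and (ii) are reciprocal, so passing from energy to doubling and back loses only $K^{\eps}$ and a constant. The power $\beta_m$ therefore relates the best doubling and the best energy available near \emph{every} set of small doubling, and not just near the extremal ones.

We stress that the set $B$ in (i) need not lie inside $A$. We do not know whether the exponent $\beta_2$ can be reached with $B\subset A$, which is the setting of the question in \cite{RS}. We also make no attempt to compute $C$.

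The next consequence does concern subsets of $A$. Let $t_{m,n}$ be the least exponent such that $E_m(A)\leq|A|^{t_{m,n}}$ for all $d$ and all $A\subset\{0,\ldots,n-1\}^d$. Following \cite{KT,DGIM,shao26}, Shao and Sun \cite{SS} proved that $t_{m,n}=2m-1-(1+o(1))\log_nC_m$. Their upper bound is a special case of a statement about all subsets of $\Z^d$.

\begin{corollary}\label{cor:dim}
Let $m\geq2$ and $\eps>0$. There is $C=C(m,\eps)$ such that, if $A\subset\Z^d$, $K\geq2$ and $E_m(A)\geq|A|^{2m-1}/K$, then some affine subspace of dimension at most
$$
 (1+\eps)\frac{\log K}{\log C_m}
$$
contains at least $K^{-C}|A|$ points of $A$. The constant $1/\log C_m$ is best possible. In particular, $t_{m,n}\leq2m-1-(1+o(1))\log_nC_m$ as $n\to\infty$.
\end{corollary}

\subsection{Other results on energy and doubling}

Katz and Koester \cite{KK} proved the first result in the direction of Theorem \ref{thm:main}(ii). They showed that if $|A-A|\leq K|A|$, then a polynomially large set $B\subset A-A$ has $E_2(B)\gg K^{-1+c}|B|^3$, for a small absolute constant $c>0$. With $A-A$ replaced by $C(A-A)$, we find that the optimal exponent is $1/\beta_2=0.377\ldots$. Fischer, Jin and Xu \cite{FJX} recently obtained a Balog--Szemer\'edi--Gowers theorem for a large number of summands, in which the structured set is again not required to lie in $A$.

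Shao \cite{shao14} related large energy to the energy of Euclidean balls by means of Freiman's theorem. Polynomial bounds in Freiman's theorem are known in groups of bounded exponent, by the work of Gowers, Green, Manners and Tao \cite{GGMT,GGMT2}. In $\Z$ they are conjectural, and the bound of Raghavan \cite{raghavan} has an extra factor $\log\log K$ in the exponent. We obtain polynomial bounds together with the Euclidean constants, without constructing a progression. Corollary \ref{cor:dim} with an unspecified constant in place of $1/\log C_m$ follows from the weak polynomial Freiman--Ruzsa theorem of \cite{GMT,GGMT}.

\subsection{Proof outline and structure of the paper}

Write $X^{+j}$ for a sum of $j$ independent copies of a random variable $X$. A wide Gaussian on $\Z^d$ satisfies $H(X^{+j})-H(X)\approx\frac d2\log j$. The corresponding ball has doubling about $2^d$ and normalized energy about $C_m^{-d}$. Our main task is to recover the number $d$ when no lattice is in sight.

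We first replace $A$ by a random variable that nearly minimizes an entropic form of the energy or doubling constant, plus a small multiple of its entropy growth. A comparison of sums with fibres shows that linear combinations of minimizers are again minimizers. It follows that $H(X^{+j})-H(X)$ is close to $\frac\sigma2\log j$ for some $\sigma\geq0$. This comparison is the fibring method of \cite{GMT,GGMT}, which Raghavan \cite{raghavan} used to obtain polynomial growth. It is related to the doubling argument of Geng and Nair \cite{GN} for Gaussian optimality.

Logarithmic growth does not yet identify the constant $C_m$. For that we show that a dilate $cX$ behaves on average like a sum of $c^2$ copies of $X$: the variable $\sum_{|c|\leq q}cX_c$ has at least the entropy of a sum of about $q^3$ copies. The proof uses the near independence of row and column sums, as in the endgames of \cite{GGMT,GGMT2}, but it makes no use of torsion. Splitting the coefficients $c$ into $2m$ or $2$ nearly equal parts then produces the constants $C_m$ and $2$.

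Section \ref{sec:entropy} contains the entropy inequalities that we need. Section \ref{sec:sets} passes between sets and random variables. The minimization and the estimate for dilates are in Section \ref{sec:compact}, and Section \ref{sec:proof} deduces Theorem \ref{thm:main} and Corollary \ref{cor:dim}.

\subsection*{Notation}
We fix $m\geq2$ and put $s=2m-1$ and $k=\log K$. Logarithms are natural, and implied constants may depend on $m$. Random variables take finitely many values. We write $H$, $I$ and $\KL$ for entropy, mutual information and relative entropy. For an integer $c$ and a random variable $X$, the symbol $cX$ denotes a dilate. We call $X$ symmetric if $-X$ has the same law. We use the Pl\"unnecke--Ruzsa inequality \cite{TV} freely: if $|A+A|\leq K|A|$ or $|A-A|\leq K|A|$, then $|hA-h'A|\leq K^{h+h'}|A|$.

\section{Entropy inequalities}\label{sec:entropy}

\subsection{Submodularity}

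If $X$ and $Y$ are independent, then $H(X+Y)-H(X)=I(Y;X+Y)\geq0$. If $Y_1,\ldots,Y_u$ are conditionally independent given $X$, then
\begin{equation}\label{eq:subadd}
 I(X;Y_1,\ldots,Y_u)\leq\sum_iI(X;Y_i).
\end{equation}
The following is the inequality of Kaimanovich and Vershik \cite{KV}, with error terms for dependence. By averaging, it also holds after conditioning on a further variable.

\begin{lemma}\label{lem:KV}
For any random variables $X,Y,Z$ in an abelian group,
$$
 H(X+Y+Z)-H(X+Y)\leq H(X+Z)-H(X)+I(X;Z)+I(Y;X,Z).
$$
\end{lemma}

\begin{proof}
The left side is at most
$$
 I(Z;X+Y+Z)\leq I(Z;X+Z,Y)\leq I(Z;X+Z)+I(Y;X,Z),
$$
and $I(Z;X+Z)=H(X+Z)-H(X)+I(X;Z)$.
\end{proof}

\begin{lemma}\label{lem:dilate}
Let $X$ be symmetric, let $c\neq0$ and $v\geq1$ be integers, and let $w\geq|c|v$. If $X^{+w}$ is independent of $X$, then
$$
 H(X^{+w}+cX)-H(X^{+w})\leq|c|\big(H(X^{+(v+1)})-H(X^{+v})\big).
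$$
\end{lemma}

\begin{proof}
We may assume that $c>0$. Write $X^{+w}=N_1+\cdots+N_c+N'$ with independent summands, where each $N_i$ is a copy of $X^{+v}$. The left side is $I(X;X^{+w}+cX)$, which is at most $I(X;X+N_1,\ldots,X+N_c)$ by data processing. Now apply \eqref{eq:subadd}.
\end{proof}

\subsection{Two functionals}\label{sec:functionals}

We treat energy and doubling in parallel. In each case we define a group $\Gamma\subset G^\nu$, a class $\cL$ of laws on $\Gamma$, an integer $\rho$ and a functional $\Phi$ on $\cL$. We identify a random variable $P$ with its law and write $P_1,\ldots,P_\nu$ for its coordinates.

\begin{enumerate}
\item[(E)] Let $\nu=2m$, $\rho=s$ and $\Gamma=\{x\in G^\nu:x_1+\cdots+x_\nu=0\}$. Let $\cL$ contain all laws on $\Gamma$, and put
$$
 \Phi(P)=\frac{s}{2m}\sum_{i=1}^{2m}H(P_i)-H(P).
$$
\item[(D)] Let $\nu=\rho=2$ and $\Gamma=G^2$. Let $\cL$ contain the laws with independent coordinates, and put
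$$
 \Phi(P)=\max H(X+Y)-\tfrac12H(P),
$$
where the maximum is over all couplings $(X,Y)$ of $P_1$ and $P_2$.
\end{enumerate}

In both cases any $\rho$ coordinates determine $P$, and $\Phi\geq0$. The functional is invariant under negation and under permutations of the coordinates.

\begin{lemma}\label{lem:fibre}
Let $P,Q\in\cL$ be independent, let $c\in\Z$, and put $S=P+cQ$. Let $Z$ be a further $\Gamma$-valued variable. In case \textup{(D)}, assume that $(P_1,Q_1,Z_1)$ and $(P_2,Q_2,Z_2)$ are independent. Let $R^\circ$ be the conditional law of $Q$ given $(S,Z)$, regarded as a random element of $\cL$. Then there is a random element $R$ of $\cL$ such that
$$
 \Phi(S)+\E\,\Phi(R)\leq\Phi(P)+\Phi(Q)+I(Q;Z\mid S).
$$
In case \textup{(E)} we may take $R=R^\circ$. In case \textup{(D)}, each marginal of $R$ has the same distribution, as a random law on $G$, as the corresponding marginal of $R^\circ$.
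\end{lemma}

\begin{proof}
The chain rule gives
\begin{equation}\label{eq:chain}
 H(S)+H(Q\mid S,Z)=H(P)+H(Q)-I(Q;Z\mid S).
\end{equation}
In case (E) we also have $H(S_i)+H(Q_i\mid S,Z)\leq H(S_i,Q_i)=H(P_i)+H(Q_i)$ for each $i$, and the result follows.

In case (D) we construct a new coupling of the two triples. First couple $S_1$ and $S_2$ so as to maximize $H(S_1+S_2)$. Given these, sample $Z_1$ and $Z_2$ independently, with $Z_i$ following its original law given $S_i$. Let $R_i$ be the original law of $Q_i$ given $(S_i,Z_i)$, and let $R$ be the product of $R_1$ and $R_2$. Finally, sample $(Q_1,Q_2)$ from a coupling of $R_1$ and $R_2$ that maximizes the entropy of the sum, and put $P_i=S_i-cQ_i$. Each triple $(P_i,Q_i,Z_i)$ has its original law, and
\begin{align*}
 H(S_1+S_2)+H(Q_1+Q_2\mid S_1,Z_1,S_2,Z_2)
 &\leq H(S_1+S_2,Q_1+Q_2)\\
 &\leq H(P_1+P_2)+H(Q_1+Q_2).
\end{align*}
The last two terms are at most the maxima defining $\Phi(P)$ and $\Phi(Q)$. Subtracting half of \eqref{eq:chain}, taken in the original coupling, completes the proof.
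\end{proof}

We call $R$ the \textbf{modified fibre}. In case (D), the entropy of a sum of independent members of $\cL$ is the sum of the entropies of its two coordinates. Hence, in both cases, $\E H(R^{+j})$ is unchanged when $R$ is replaced by $R^\circ$. The same is true for the expected entropy of a sum of independently chosen modified fibres.

\section{Comparison between sets and random variables}\label{sec:sets}

We begin by using the usual Balog--Szemer\'edi--Gowers theorem to obtain polynomial doubling while keeping almost all of the normalized energy.

\begin{lemma}\label{lem:start}
Let $0<\eps<1$, $K\geq2$ and $E_m(A)\geq|A|^s/K$. Then there is $A_0\subset A$ such that
$$
 |A_0|\geq K^{-O_\eps(1)}|A|,\qquad |A_0-A_0|\leq K^{O_\eps(1)}|A_0|,\qquad E_m(A_0)\geq K^{-1-\eps}|A_0|^s.
$$
\end{lemma}

\begin{proof}
Choose a nonempty $A'\subset A$ maximizing $E_m(A')/|A'|$. Then
$$
 |A'|^s\geq E_m(A')\geq|A'||A|^{s-1}/K.
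$$
Thus $|A'|\geq|A|/K$, and we may replace $A$ by $A'$. Now $E_m(A\setminus S)\leq(1-|S|/|A|)E_m(A)$ for all $S\subset A$. Hence at least $|S||A|^{s-1}/K$ of the solutions counted by $E_m(A)$ have an entry in $S$.

Since $E_m(A)\leq|A|^{2m-4}E_2(A)$, the Balog--Szemer\'edi--Gowers theorem gives $S_0\subset A$ with $|S_0|\geq K^{-O(1)}|A|$ and $|S_0\pm S_0|\leq K^{O(1)}|S_0|$. Put
$$
 \theta=\frac{(1-2^{-\eps/2})|S_0|}{4m^2K|A|}.
$$
We define $S_0\subset S_1\subset\cdots\subset A$ as follows. To form $S_{i+1}$, start with $S_i$. As long as a translate of $S_i$ or $-S_i$ contains at least $\theta|A|$ elements of $A$ not yet included, add those elements. This happens at most $1/\theta$ times.

Consider the solutions with one entry in $S_i$ and another outside $S_{i+1}$. After fixing these two positions and the remaining $s-1$ entries, we have at most $\theta|A|$ choices. So there are at most $4m^2\theta|A|^s$ such solutions, and
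$$
 E_m(S_{i+1})\geq2^{-\eps/2}|S_i||A|^{s-1}/K.
$$
For some $i=O(1/\eps)$ we have $|S_{i+1}|\leq K^{\eps/2}|S_i|$. Then $A_0=S_{i+1}$ has the required energy. It contains $S_0$ and is covered by $K^{O_\eps(1)}$ translates of $S_0$ and $-S_0$, which gives the other two bounds.
\end{proof}

The next proposition produces a set with small iterated sumsets. Level sets of the function $\tau$ below are also used in \cite[Section 4]{raghavan}.

\begin{proposition}\label{prop:sumset}
Let $X$ be symmetric, let $\ell\geq1$, and put $t=H(X^{+(\ell+1)})-H(X^{+\ell})$. There is a subset $S=-S$ of the support of $X$ such that
$$
 \log|S|\geq H(X)-1-2\ell t,\qquad
 \log\frac{|\ell S|}{|S|}\leq H(X^{+\ell^2})-H(X)+2+2\ell t.
$$
\end{proposition}

\begin{proof}
For $x$ in the support of $X$, let $\tau(x)=\KL(x+X^{+\ell}\,\|\,X^{+(\ell+1)})$. Then $\tau$ is nonnegative and even, and $\E\tau(X)=t$. Put $Z=\lfloor\ell\tau(X)\rfloor$. Comparison with the law $z\mapsto2^{-z-1}$ shows that $H(Z)\leq1+\E Z\leq1+\ell t$. Hence some value $z$ satisfies
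$$
 H(X\mid Z=z)-z\geq H(X)-1-2\ell t.
$$
Let $S$ be the corresponding level set, so that $\log|S|\geq H(X\mid Z=z)$. For $x_1,\ldots,x_\ell\in S$, data processing gives
$$
 \KL\big(x_1+\cdots+x_\ell+X^{+\ell^2}\,\big\|\,X^{+\ell(\ell+1)}\big)\leq\sum_i\tau(x_i)\leq z+1.
$$
Let $T$ be uniform on $\ell S$ and independent of $X^{+\ell^2}$. Mutual information is at most the average relative entropy to any fixed law, so $I(T;T+X^{+\ell^2})\leq z+1$. Therefore
$$
 \log|\ell S|\leq H(T+X^{+\ell^2})\leq H(X^{+\ell^2})+z+1,
$$
and both assertions follow from the choice of $z$.
\end{proof}

\begin{proposition}\label{prop:energy}
Let $X$ take values in a finite set $\Omega$, and let $\Delta\geq1$. Suppose that $\log|\Omega|-H(X)$ and $H(X^{+2m})-H(X)$ are at most $\Delta$. Put
$$
 \eta=H(X^{+2m})-H(X)-s\big(H(X^{+2m})-H(X^{+s})\big).
$$
For every $\theta>0$ there is a nonempty set $B\subset\Omega$ such that
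$$
 \log\frac{|B|^s}{E_m(B)}+\theta\log\frac{|\Omega|}{|B|}\leq\eta+O(\theta\Delta+\log2\Delta).
$$
\end{proposition}

\begin{proof}
Let $W=(W_1,\ldots,W_{2m})$ consist of independent copies of $X$, with sum $S$. The chain rule gives
$$
 sH(W_1\mid S)-H(W\mid S)=\eta,\qquad H(W_1\mid S)\geq\log|\Omega|-2\Delta.
$$
Let $p_S$ be the common law of the $W_i$ given $S$, and put $\xi(x)=-\log(|\Omega|p_S(x))$. We have $\E\xi(W_i)\geq-2\Delta$, and $\xi(W_i)>u$ with probability at most $e^{-u}$. Thus $\E|\xi(W_i)|=O(\Delta)$, and the integer $L_i=\lfloor\xi(W_i)\rfloor$ has entropy $O(\log2\Delta)$.

Put $Z=(S,L_1,\ldots,L_{2m})$ and $B_i=\{x:\lfloor\xi(x)\rfloor=L_i\}$. The set $B_i$ is determined by $Z$, contains $W_i$, and has at most $|\Omega|e^{L_i+1}$ elements. Hence
$$
 \log|\Omega|-O(\Delta)\leq H(W_1\mid Z)\leq\E\log|B_1|\leq H(W_1\mid S)+1.
$$
By H\"older's inequality on the dual group, at most $\prod_iE_m(B_i)^{1/(2m)}$ tuples in $B_1\times\cdots\times B_{2m}$ have sum $S$. Using the symmetry in $i$, we get
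$$
 \E\log E_m(B_1)\geq H(W\mid Z)\geq H(W\mid S)-O(\log2\Delta).
$$
So the asserted inequality holds on average for $B=B_1$.
\end{proof}

\section{A compactness argument}\label{sec:compact}

This section is devoted to the following statement, in which $\sigma$ plays the role of the dimension.

\begin{proposition}\label{prop:dimension}
Let $C',J\geq2$ and $0<\eps,\delta<1$. There is an integer $C=C(m,C',J,\eps,\delta)$ with the following property. Let $K\geq2$ and $|A-A|\leq K^{C'}|A|$, and assume one of the following.
\begin{enumerate}
\item[\textup{(E)}] $E_m(A)\geq|A|^s/K$. In this case put $\kappa=C_m$.
\item[\textup{(D)}] $|A+A|\leq K|A|$ or $|A-A|\leq K|A|$. In this case put $\kappa=2$.
\end{enumerate}
Then there are a symmetric random variable $X$ with values in $C(A-A)$ and a number $0\leq\sigma\leq(1+\eps)k/\log\kappa$ such that $H(X)\geq\log|A|-Ck$ and
$$
 \Big|H(X^{+j})-H(X)-\frac\sigma2\log j\Big|\leq\delta k\qquad(1\leq j\leq J).
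$$
\end{proposition}

Fix one of the two cases, and use the corresponding notation from Section \ref{sec:functionals}. Suppose that the proposition fails. For each integer $\omega\geq2$, choose a counterexample $(G,A,K)$ with $C=\omega^\omega$, and translate $A$ so that $0\in A$. The objects below depend on $\omega$. In this section $O(\cdot)$ and $o(\cdot)$ refer to $\omega\to\infty$ with all other parameters fixed, while $O_m(\cdot)$ has a constant depending only on $m$. We also fix an integer $a$, sufficiently large in terms of $m$ and $\eps$, and put $M=2^a$.

\subsection{Extremal configurations}

A \textbf{configuration} is a tuple $\bP=(P^1,\ldots,P^M)$ of independent members of $\cL$. Let $\bar H(\bP)$ and $\Phi(\bP)$ be the averages of $H(P^i)$ and $\Phi(P^i)$. Define
$$
 \psi(\bP)=H\Big(\sum_iP^i\Big)-\bar H(\bP),\qquad
 \psi'(\bP)=\frac1M\sum_lH\Big(\sum_{i\neq l}P^i\Big)-\bar H(\bP).
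$$
Then $0\leq\psi'\leq\psi$. We shall minimize
$$
 F=\Phi+\lambda\sqrt{k\psi}+\lambda\sqrt{k\psi'},\qquad \lambda=\frac{\eps}{8\sqrt{2\rho C'M+1}}.
$$
For an integer $D\geq1$, let $\cA_D$ be the set of configurations with $\bar H\geq\rho\log|A|-Dk$ in which every coordinate of every $P^i$ takes values in $D(A-A)$. Let $F_D$ be the infimum of $F$ on $\cA_D$. By the Pl\"unnecke--Ruzsa inequality, any $P\in\cL$ with coordinates in $D(A-A)$ satisfies
\begin{equation}\label{eq:upper}
 H(P)\leq\rho\log|A|+2\rho C'Dk.
\end{equation}

In case (E), let each $P^i$ be uniform on the tuples $(a_1,\ldots,a_m,-a_{m+1},\ldots,-a_{2m})\in\Gamma$ with all $a_l\in A$. In case (D), let each $P^i$ be uniform on $A\times A$ or $A\times(-A)$, according to the hypothesis. This configuration lies in $\cA_1$ and has $\Phi\leq k$. By \eqref{eq:upper} it has $\psi\leq(2\rho C'M+1)k$. Thus $F_1\leq(1+\eps/4)k$.

By the pigeonhole principle, there is $D\in\{1,\omega,\ldots,\omega^{\omega-1}\}$ with $F_D-F_{\omega D}\leq2k/\omega$. Fix this $D$, and choose $\bP_0\in\cA_D$ with $F(\bP_0)\leq F_D+k/\omega$. After passing to a subsequence, we have
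\begin{equation}\label{eq:profile}
 (\Phi,\psi,\psi')=(\phi,\alpha,\alpha')k+o(k)
\end{equation}
at $\bP_0$, for constants $0\leq\phi\leq1+\eps/4$ and $0\leq\alpha'\leq\alpha$.

We call a randomly chosen configuration \textbf{admissible} if its coordinates lie in $O(D)(A-A)$ and $\E\bar H\geq\rho\log|A|-O(Dk)$. A nonrandom configuration is \textbf{extremal} if it is admissible and satisfies \eqref{eq:profile}.

\begin{lemma}\label{lem:minimal}
Every admissible random configuration satisfies
$$
 \E\Phi+\lambda\sqrt{k\,\E\psi}+\lambda\sqrt{k\,\E\psi'}\geq\big(\phi+\lambda\sqrt\alpha+\lambda\sqrt{\alpha'}\big)k-o(k).
$$
\end{lemma}

\begin{proof}
By \eqref{eq:upper} and Markov's inequality, the configuration lies in $\cA_{\omega D}$ with probability $1-O(1/\omega)$. Since $F\geq0$, we get $\E F\geq F(\bP_0)-o(k)$. Now use Jensen's inequality.
\end{proof}

\begin{lemma}\label{lem:closure}
Let $\bP$ and $\bQ$ be independent extremal configurations, and fix $c\in\Z$. Then the configuration $\bS$ with $S^i=P^i+cQ^i$ is extremal, and
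$$
 I\Big(\sum_iQ^i;\,S^1,\ldots,S^M\Bigm|\sum_iS^i\Big)=o(k).
$$
\end{lemma}

\begin{proof}
Denote this mutual information by $I_0$. Apply Lemma \ref{lem:fibre} to each pair $(P^i,Q^i)$, with $Z$ constant, and let $\bR$ consist of the modified fibres, chosen independently. The chain rule gives
\begin{align*}
 \bar H(\bS)+\E\bar H(\bR)&=\bar H(\bP)+\bar H(\bQ),\\
 H\Big(\sum_iS^i\Big)+\E H\Big(\sum_iR^i\Big)&=H\Big(\sum_iP^i\Big)+H\Big(\sum_iQ^i\Big)-I_0,
\end{align*}
and similarly when one index is omitted from the sums. The first identity, with \eqref{eq:upper} and $\bar H(\bS)\geq\bar H(\bP)$, shows that $\bS$ and $\bR$ are admissible. Moreover,
$$
 f(\bS)+\E f(\bR)\leq f(\bP)+f(\bQ)\qquad(f=\Phi,\psi,\psi'),
$$
and the difference between the two sides is $I_0$ when $f=\psi$.

Along any subsequence, we may pass to a further subsequence on which $(\Phi,\psi,\psi')/k$ at $\bS$, and its expectation at $\bR$, converge. Call the limits $(\phi_i,\alpha_i,\alpha_i')$ for $i=1,2$. Then
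$$
 \phi_1+\phi_2\leq2\phi,\qquad\alpha_1+\alpha_2\leq2\alpha,\qquad\alpha_1'+\alpha_2'\leq2\alpha'.
$$
On the other hand, Lemma \ref{lem:minimal} gives
$$
 \phi_i+\lambda\sqrt{\alpha_i}+\lambda\sqrt{\alpha_i'}\geq\phi+\lambda\sqrt\alpha+\lambda\sqrt{\alpha'}\qquad(i=1,2).
$$
The square root is strictly increasing and strictly concave, so adding these two inequalities forces $\alpha_i=\alpha$ and $\alpha_i'=\alpha'$. It then follows that $\phi_i=\phi$. This proves both assertions.
\end{proof}

Extremality is preserved by permuting the indices $1,\ldots,M$, by permuting the coordinates of $\Gamma$, and by negation. Add together independent copies of the images of $\bP_0$ under the finite group generated by these operations. By Lemma \ref{lem:closure}, the result is an extremal configuration. Its members have a common law $P$, which is symmetric and invariant under permutations of the coordinates.

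A \textbf{form} is a linear combination of independent copies of $P$ with fixed integer coefficients, at least one of which equals $1$. If $Q$ is a form, then Lemma \ref{lem:closure} shows that $(Q,\ldots,Q)$ is extremal. In particular $\Phi(Q)=\phi k+o(k)$. The coordinates of $Q$ have a common law, so
\begin{equation}\label{eq:coordinate}
 H(Q)=\begin{cases}\rho H(Q_1)-\phi k+o(k)&\text{in case (E)},\\ \rho H(Q_1)&\text{in case (D)}.\end{cases}
\end{equation}

\begin{lemma}\label{lem:log}
There is $r\geq0$ such that $\alpha'=\frac12\rho r\log(M-1)$ and, for every form $Q$ and every fixed $j\geq1$,
$$
 H(Q^{+j})=H(Q)+\tfrac12\rho rk\log j+o(k),\qquad
 H(Q_1^{+j})=H(Q_1)+\tfrac12rk\log j+o(k).
$$
\end{lemma}

\begin{proof}
The function $f(j)=(H(Q^{+j})-H(Q))/k$ is nondecreasing. Since $Q^{+j}$ is a form, \eqref{eq:profile} gives
$$
 f(Mj)=f(j)+\alpha+o(1),\qquad f((M-1)j)=f(j)+\alpha'+o(1).
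$$
Comparing powers of $M$ with powers of $M-1$ shows that $\alpha/\log M=\alpha'/\log(M-1)$. Call this ratio $\rho r/2$. If $u,v\geq0$ are integers with $M^u/(M-1)^v\leq j$, then
$$
 f(j)\geq u\alpha-v\alpha'-o(1)=\tfrac12\rho r\log\frac{M^u}{(M-1)^v}-o(1).
$$
The corresponding upper bound holds when $M^u/(M-1)^v\geq j$. These ratios are dense in $(0,\infty)$, which proves the first formula. The second follows from \eqref{eq:coordinate}.
\end{proof}

\subsection{Sums of dilates}

For $q\geq1$, consider the form
$$
 T_q=\sum_{|c|\leq q}cP^{(c)},
$$
where the $P^{(c)}$ are independent copies of $P$. Put $n=aM+1$, so that $2^{n-1}=M^M$. When $q$ is about $\sqrt n$, the next proposition says that $T_q$ has at least the entropy of about $q^3$ copies of $P$.

\begin{proposition}\label{prop:dilates}
For every fixed integer $q\geq\sqrt{2n\log n}$,
$$
 H(T_q)-H(P)\geq\rho rk\Big(\frac34\log n-O_m(\log\log n)\Big)-o(k).
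$$
\end{proposition}

\begin{proof}
Take independent copies $P^{(x)}$ of $P$, indexed by $x\in\{0,1\}^n$, and put
$$
 S=\sum_xP^{(x)},\qquad V_i=\sum_xx_iP^{(x)},\qquad h(i)=H(V_1+\cdots+V_i\mid S).
$$
The variables $V_i$ are exchangeable given $S$. By Lemma \ref{lem:log},
\begin{equation}\label{eq:h1}
 h(1)=2H(P^{+2^{n-1}})-H(P^{+2^n})=H(P)+\tfrac12\rho rk\log2^{n-2}+o(k).
\end{equation}
We shall bound $h(n)$ from below and from above.

\smallskip
\emph{Step 1: near independence.} Consider an array of independent copies of $P$ with two rows and $M^u$ columns. Let $I_u$ be the mutual information between the sum of the second row and the list of column sums, given the total sum. Thus $I_0=0$. For $u\geq1$, divide the columns into $M$ equal blocks. By Lemma \ref{lem:closure}, revealing the block totals gives $o(k)$ information about the second row sum. The blocks are independent, so revealing the column sums after that gives at most $MI_{u-1}$ more. Hence $I_u=o(k)$ for each fixed $u$.

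Now take the rows to be $\{x_i=0\}$ and $\{x_i=1\}$, and let a column consist of two points differing only in coordinate $i$. There are $M^M$ columns, and the column sums determine $V_l$ for $l\neq i$. Therefore
\begin{equation}\label{eq:indep}
 I\big(V_i;(V_l)_{l\neq i}\bigm|S\big)=o(k).
\end{equation}
Apply Lemma \ref{lem:KV}, conditionally on $S$, to $V_1+\cdots+V_{i-1}$, $V_i$ and $V_{i+1}$. It gives $h(i+1)-h(i)\leq h(i)-h(i-1)+o(k)$ for $2\leq i<n$. Consequently
\begin{equation}\label{eq:increment}
 h(n)-h(n-1)\leq\frac{h(n)-h(1)}{n-1}+o(k).
\end{equation}

\smallskip
\emph{Step 2: the lower bound for $h(n)$.} Put $V=V_n$ and $N=V_1+\cdots+V_{n-1}$. Let $V^{(1)},\ldots,V^{(M)}$ be conditionally independent copies of $V$ given $(S,N)$. By \eqref{eq:subadd} and \eqref{eq:indep},
$$
 I\big(V^{(1)}+\cdots+V^{(u-1)};N,V^{(u)}\bigm|S\big)\leq(u-1)I(V;N\mid S)=o(k).
$$
Repeated use of Lemma \ref{lem:KV} now gives
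$$
 H\Big(\sum_uV^{(u)}\Bigm|S,N\Big)\leq H\Big(N+\sum_uV^{(u)}\Bigm|S\Big)
 \leq h(n-1)+M\big(h(n)-h(n-1)\big)+o(k).
$$

Apply Lemma \ref{lem:fibre} to the independent forms $S-V$ and $V$, with $c=1$ and $Z=N$. Since $S$ is also a form, the modified fibre $R$ satisfies $\E\Phi(R)\leq\phi k+o(k)$. We have $\E H(R)=H(V\mid S,N)=h(1)+o(k)$. Choose the law $R$ once and let $\bR=(R,\ldots,R)$. This random configuration is admissible by \eqref{eq:h1}. The last display and \eqref{eq:increment} give
$$
 \E\psi(\bR)\leq\Big(1+\frac{M-1}{n-1}\Big)\big(h(n)-h(1)\big)+o(k).
$$
Since $\psi'\leq\psi$ and $\alpha'\leq\alpha$, Lemma \ref{lem:minimal} implies that $\E\psi(\bR)\geq\alpha'k-o(k)$. Recalling that $n=aM+1$ and $M=2^a$, we conclude that
\begin{equation}\label{eq:hn-lower}
 h(n)-h(1)\geq\frac{a}{a+1}\alpha'k-o(k)\geq\tfrac12\rho rk\big(\log n-O_m(\log\log n)\big)-o(k).
\end{equation}

\smallskip
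\emph{Step 3: the upper bound for $h(n)$.} Put $c_x=x_1+\cdots+x_n-\lfloor n/2\rfloor$. Subtracting a multiple of $S$ and dropping the conditioning gives $h(n)\leq H(\sum_xc_xP^{(x)})$. Each coefficient occurs at most
$$
 w=\binom n{\lfloor n/2\rfloor}
$$
times, and $2^n/(n+1)\leq w\leq2^n/\sqrt n$. Thus the terms with $|c_x|\leq q$ can be completed to a copy of $T_q^{+w}$ by adding independent summands. By Hoeffding's inequality, there are at most $2^{n+1}e^{-2q^2/n}\leq2^{n+1}n^{-4}$ other terms.

The variable $T_q^{+w}$ has $P^{+w}$ as an independent summand. Apply Lemma \ref{lem:KV}, and then Lemma \ref{lem:dilate} with $v=\lfloor w/n\rfloor\geq2^{n-1}/n^2$. Together with Lemma \ref{lem:log}, these show that adding one of the other terms increases the entropy by at most
$$
 n\big(H(P^{+(v+1)})-H(P^{+v})\big)\leq\frac{n\rho rk}{2v}+o(k)\leq\frac{n^3\rho rk}{2^n}+o(k).
$$
Their total contribution is therefore at most $\rho rk+o(k)$, and
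\begin{equation}\label{eq:hn-upper}
 h(n)\leq H(T_q)+\tfrac12\rho rk\log\frac{2^n}{\sqrt n}+\rho rk+o(k).
\end{equation}
The proposition follows from \eqref{eq:h1}, \eqref{eq:hn-lower} and \eqref{eq:hn-upper}.
\end{proof}

\subsection{The constants $C_m$ and $2$}

Let $X=P_1$, and let $t(q)k$ be the entropy of one coordinate of $T_q$.

\begin{lemma}\label{lem:hermite}
For every fixed $q\geq1$,
$$
 t(\nu q)-t(q)\leq\tfrac32r\log\nu+\phi-r\log\kappa+o(1).
$$
\end{lemma}

\begin{proof}
Take independent copies $X_c$ of $X$, and define
$$
 Y_i=\sum_{|c|\leq\nu q}\Big\lfloor\frac{c+i-1}{\nu}\Big\rfloor X_c\qquad(1\leq i\leq\nu).
$$
By Hermite's identity, $\sum_iY_i=\sum_ccX_c$, which has entropy $t(\nu q)k$. The coefficients of $Y_i$ lie in $[-q,q]$, and each value occurs at most $\nu$ times. So there are variables $Y_i'$, independent of each other and of the $X_c$, such that $Y_i+Y_i'$ has the law of a coordinate of $T_q^{+\nu}$.

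In case (D), the pair $(Y_1+Y_1',Y_2+Y_2')$ is a coupling of the two coordinates of $T_q^{+2}$. Since $\Phi(T_q^{+2})=\phi k+o(k)$, Lemma \ref{lem:log} gives
$$
 t(2q)\leq\phi+t(q)+\tfrac12r\log2+o(1),
$$
which is the assertion.

In case (E), let $Y=(Y_1,\ldots,Y_\nu)$ and let $Q$ be a copy of $T_q^{+\nu s}$ independent of everything above. The coordinates of $Q$ sum to zero, so $Q+Y$ determines $\sum_iY_i$. Hence
$$
 H\Big(\sum_iY_i\Big)+H(Q)=H\Big(\sum_iY_i\Big)+H(Q+Y\mid Y)\leq H(Q+Y)\leq\sum_iH(Q_i+Y_i+Y_i').
$$
As $\nu s+\nu=\nu^2$, each variable on the right has the law of a coordinate of $T_q^{+\nu^2}$. By \eqref{eq:coordinate} and Lemma \ref{lem:log},
$$
 t(\nu q)+s\Big(t(q)+\frac r2\log(\nu s)\Big)-\phi\leq\nu\Big(t(q)+\frac r2\log\nu^2\Big)+o(1).
$$
This rearranges to the assertion, since $\nu=s+1$ and $C_m^2=s^s/\nu^{s-1}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:dimension}]
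Let $\nu^u$ be the least power of $\nu$ that is at least $\sqrt{2n\log n}$. Proposition \ref{prop:dilates} and \eqref{eq:coordinate} give
$$
 t(\nu^u)-H(X)/k\geq r\Big(\frac32u\log\nu-O_m(\log2u)\Big)-o(1).
$$
By symmetry, $t(1)=H(X)/k+\frac12r\log2+o(1)$. Sum Lemma \ref{lem:hermite} over $q=1,\nu,\ldots,\nu^{u-1}$ and let $\omega\to\infty$. We obtain
$$
 \phi\geq r\Big(\log\kappa-O_m\Big(\frac{\log2u}{u}\Big)\Big).
$$
Now $\phi\leq1+\eps/4$, and $u\to\infty$ as $a\to\infty$. If $a$ was chosen large enough in terms of $m$ and $\eps$, it follows that $r\leq(1+\eps)/\log\kappa$.

The variable $X$ is symmetric, takes values in $O(D)(A-A)$, and has
$$
 H(X)\geq H(P)/\rho\geq\log|A|-O(Dk).
$$
Since $D\leq\omega^{\omega-1}$, Lemma \ref{lem:log} shows that for large $\omega$ the conclusion holds with $\sigma=rk$ and $C=\omega^\omega$. This contradicts the choice of $(G,A,K)$.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

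Throughout this section we assume that $\eps\leq1/10$. It is enough to prove each statement with $O(\eps)$ in place of $\eps$.

\subsection{Proof of Theorem \ref{thm:main}\textup{(i)}}

Choose an integer $\ell$ with $\ell^\eps\geq e^{10}L^6$, and let $A_0$ be given by Lemma \ref{lem:start}. Apply case (E) of Proposition \ref{prop:dimension} to $A_0$, with $K^{1+\eps}$ in place of $K$, $J=\ell^2$ and $\delta=1/(10\ell)$. We obtain $X$ and
$$
 \sigma\leq(1+\eps)^2k/\log C_m\leq5k,
$$
with errors at most $k/(5\ell)$ in the formula for $H(X^{+j})$. In Proposition \ref{prop:sumset} we then have $2\ell t\leq\sigma+4k/5$. Since $k\geq\log2$, that proposition gives a symmetric set $S\subset C(A_0-A_0)$ with
$$
 |S|\geq K^{-O_{L,\eps}(1)}|A|,\qquad|\ell S|\leq\ell^\sigma K^{10}|S|.
$$

Put $\gamma=\sigma+\eps k$, and choose $1\leq i\leq\ell$ maximizing $|iS|/i^\gamma$. Then
$$
 i^\gamma\leq|iS|/|S|\leq\ell^\sigma K^{10}.
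$$
If $i>\ell/L$, this would give $\ell^{\eps k}<L^\gamma K^{10}\leq(e^{10}L^6)^k$, contrary to the choice of $\ell$. So $Li\leq\ell$, and the symmetric set $B=iS$ satisfies
$$
 |hB|\leq h^\gamma|B|\quad(1\leq h\leq L),\qquad\gamma\leq(1+O(\eps))k/\log C_m.
$$
The case $h=2$ is the bound for $|B\pm B|$. Finally, $B\subset\ell C(A_0-A_0)$, so both $|B|$ and $|A_0-B|$ are at most $K^{O_{L,\eps}(1)}|A|$. By averaging, some $x$ satisfies
$$
 |A_0\cap(x+B)|\geq\frac{|A_0||B|}{|A_0-B|}\geq K^{-O_{L,\eps}(1)}\max(|A|,|B|).
$$

\subsection{Proof of Theorem \ref{thm:main}\textup{(ii)}}

Apply case (D) of Proposition \ref{prop:dimension} with $C'=2$, $J=2m$ and $\delta=\eps$. We obtain $X$ with values in $\Omega=C(A-A)$, and $\sigma\leq(1+\eps)k/\log2$. The hypotheses of Proposition \ref{prop:energy} hold with $\Delta=C''k$ for some $C''=C''(m,\eps)\geq2$. Moreover,
$$
 \eta=\frac\sigma2\Big(\log2m-s\log\frac{2m}s\Big)+O(\eps k)=\sigma\log C_m+O(\eps k)\leq\Big(\frac1{\beta_m}+O(\eps)\Big)k.
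$$
Take $\theta=\eps/C''$, and note that $\log2\Delta\leq\eps k+O_\eps(1)$. We obtain $B\subset\Omega$ with
$$
 \log\frac{|B|^s}{E_m(B)}+\frac\eps{C''}\log\frac{|\Omega|}{|B|}\leq\Big(\frac1{\beta_m}+O(\eps)\Big)k+O_\eps(1).
$$
Both terms on the left are nonnegative. The bound for the first is the required energy estimate, and the bound for the second gives $|B|\geq K^{-O_\eps(1)}|A|$.

\subsection{Proof of Theorem \ref{thm:main}\textup{(iii)}}\label{sec:sharp}

We use the following case of the Freiman--Bilu theorem \cite{GT}. A finite set $B\subset\Z^d$ with $|B+B|\leq2^{d-1}|B|$ is covered by $O_d(1)$ affine hyperplanes.

Suppose that (ii) holds with an exponent $b'>0$ and a constant $C$, and let $b>b_m$. We claim that $bb'\geq1$. Apply (ii) to $\{1,\ldots,N\}^d$, whose doubling is at most $2^d$. This gives a set $A$ in a cube of side $O(N)$ with
\begin{equation}\label{eq:example}
 |A|\gg_dN^d,\qquad E_m(A)\geq|A|^s/K,\qquad K=2C\cdot2^{b'd}.
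\end{equation}
By the definition of $b_m$, there is $B\subset\Z^d$ with $|A\cap B|\gg_dN^d$ and $|B+B|\ll K^b|B|$, where the last constant is independent of $d$ and $N$. A hyperplane contains $O_d(N^{d-1})$ points of $A$. For large $N$ we must therefore have $|B+B|>2^{d-1}|B|$. Hence $2^d\ll2^{bb'd}$, and the claim follows on letting $d\to\infty$.

Taking $b'$ close to $1/\beta_m$, as (ii) allows, gives $b_m\geq\beta_m$. Taking $b$ close to $\beta_m$, as (i) allows, gives $b'\geq1/\beta_m$.

\subsection{Proof of Corollary \ref{cor:dim}}

We combine Theorem \ref{thm:main}(i) with the reduction modulo $2$ of Green, Manners and Tao \cite{GMT}. For independent $X,Y$, put
$$
 \dd[X;Y]=H(X-Y)-\tfrac12H(X)-\tfrac12H(Y)\geq0,
$$
and let $U_S$ be uniform on $S$. We need two known facts. First, for a homomorphism $\pi$, the sum of $\dd[\pi X;\pi Y]$ and the average distance between the fibres $(X\mid\pi X)$ and $(Y\mid\pi Y)$ is at most $\dd[X;Y]$ \cite[Proposition 1.4]{GMT}. Second, if $X,Y$ take values in a finite vector space over $\F_2$, then some subspace $W$ satisfies $\dd[X;U_W]+\dd[Y;U_W]\leq11\,\dd[X;Y]$ \cite[Theorem 1.8]{GGMT}.

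Put $\eta=\eps/100$, $i=\lceil200/\eps^2\rceil$, $L=2^{i+1}$ and $\gamma=(1+\eps)k/\log C_m$. Let $B$ and $x$ be given by Theorem \ref{thm:main}(i). Choose nonempty $S,T\subset B$ minimizing
$$
 \dd[U_S;U_T]-\eta\log(|S||T|).
$$
Comparison with $S=T=B$ shows that $|S|,|T|\geq2^{-\gamma/\eta}|B|$. Let $\Lambda$ be the lattice generated by $S-S$ and $T-T$, and let $e$ be its rank. Let $X,Y$ be uniform on translates of $S,T$ that lie in $\Lambda$.

For a subspace $W$ of $\Lambda/2\Lambda$, let $\pi_W:\Lambda\to(\Lambda/2\Lambda)/W$ be the quotient map, and put $\Sigma(W)=H(\pi_WX)+H(\pi_WY)$. The first fact and the minimality of $(S,T)$ give
$$
 \dd[\pi_WX;\pi_WY]\leq\eta\Sigma(W).
$$
Choose $W$ minimizing $(1-\eps)\log|W|+\frac12\Sigma(W)$. The second fact gives $W'\supset W$ with
$$
 \Sigma(W')+\log|W'/W|-\tfrac12\Sigma(W)=\dd[\pi_WX;U_{W'/W}]+\dd[\pi_WY;U_{W'/W}]\leq11\eta\Sigma(W).
$$
It follows that
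$$
 (1-\eps)\log|W'/W|+\tfrac12\Sigma(W')\leq(1-\eps)\big(\tfrac12+11\eta\big)\Sigma(W).
$$
This contradicts the choice of $W$ unless $\Sigma(W)=0$. By the definition of $\Lambda$, we conclude that $W=\Lambda/2\Lambda$. Comparing $W$ with the zero subspace, and exchanging $S$ and $T$ if necessary, we get
$$
 H(X\bmod2\Lambda)\geq(1-\eps)e\log2.
$$

If $Z$ takes values in $\Lambda$ and is independent of $X$, then $H(X+2Z)\geq H(X\bmod2\Lambda)+H(Z)$. For independent copies $X_0,\ldots,X_i$ of $X$, induction therefore gives
$$
 \log|S|+i(1-\eps)e\log2\leq H\Big(\sum_{l=0}^i2^lX_l\Big)\leq\log|LB|\leq\log|B|+(i+1)\gamma\log2.
$$
Hence
$$
 e\leq\frac{i+1+1/\eta}{i(1-\eps)}\,\gamma\leq(1+O(\eps))\frac{k}{\log C_m}.
$$
Some translate of $S$ contains at least $|A\cap(x+B)||S|/|B-B|\geq K^{-O_\eps(1)}|A|$ points of $A$, and this translate lies in an affine subspace of dimension $e$. This proves the first assertion.

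The sets \eqref{eq:example}, with $b'$ close to $1/\beta_m$, have $\log K/\log C_m\leq(1+O(\eps))d$ for large $d$. As $N\to\infty$, the proportion of their points in any hyperplane tends to zero. So the constant is best possible.

Finally, let $A\subset\{0,\ldots,n-1\}^d$ and $K_0=|A|^s/E_m(A)$. An affine subspace of dimension $e$ contains at most $n^e$ points of the cube. The first assertion gives
$$
 |A|\leq\max(K_0,2)^{C+(1+\eps)\log n/\log C_m}.
$$
Applying this to Cartesian powers of $A$ replaces $\max(K_0,2)$ by $K_0$. Thus
$$
 t_{m,n}\leq s-\Big(C+(1+\eps)\frac{\log n}{\log C_m}\Big)^{-1},
$$
and the last assertion follows since $\eps$ is arbitrary.

\end{document}
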